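\documentclass[11pt]{amsart}
\usepackage{amssymb}
\parskip=\smallskipamount

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\dibar}{\overline\partial}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\numberwithin{equation}{section}

\begin{document}
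\title[The Oka principle with growth conditions]
{The Oka principle with growth conditions \\ and analytic cycles of finite order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a complex affine algebraic variety of dimension $n$, possibly singular, and let $r,s\ge n$. We show that every continuous map from $X$ to the Grassmannian of $r$-planes in $\C^{r+s}$ is homotopic to a holomorphic map whose derivative grows polynomially, with an exponent that depends only on $X$. Runge approximation can be included. If $X$ is smooth, it follows that its topological $K$-theory is realized by holomorphic vector bundles of finite order, and that its even rational cohomology is spanned by analytic subvarieties of finite order. This solves a problem posed by Griffiths in 1972.
\end{abstract}
\maketitle

\section{Introduction}
We prove an {\em Oka principle with growth conditions} for maps from affine algebraic varieties to Grassmannians in the stable range. We use it to solve Griffiths' problem of realizing the $K$-theory and the even cohomology of a smooth affine variety by holomorphic objects of finite order. The main results are Theorem \ref{main} and Corollaries \ref{bundles} and \ref{cycles}.

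Throughout, $X\subset\C^N$ is a reduced closed algebraic subvariety of dimension $n\ge1$. When we call $X$ smooth we also assume that it is connected. We write
\[
  \br z=(1+|z|^2)^{1/2},\qquad X_R=\{z\in X\colon |z|\le R\}.
\]
The Grassmannian $\Gr(r,r+s)$ of $r$-planes in $\C^{r+s}$ carries its standard K\"ahler metric, the tautological subbundle $\cU$, and the quotient bundle $\cQ$.

\begin{definition}
\label{exponent}
A holomorphic map $f\colon X\to\Gr(r,r+s)$ has {\em exponent} $\rho$ if there is a constant $C$ such that
\[
  \dist\bigl(f(z),f(z')\bigr)\le CR^\rho|z-z'|,\qquad R\ge1,\quad z,z'\in X_R.
\]
\end{definition}

Such a map satisfies $|df_z|=O(\br z^\rho)$ on the regular locus of $X$. The next notions come from the function theory of finite order developed by Griffiths \cite{Griffiths} and by Cornalba and Griffiths \cite{CG}.

\begin{definition}
\label{finite-order}
Let $X$ be smooth, with the K\"ahler form $\omega$ induced from $\C^N$. The following objects have {\em finite order} if the stated bound holds for some constants $C$ and $\kappa$:
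\begin{itemize}
\item[(a)] a function $g\in\cO(X)$ with $\log|g(z)|\le C\br z^\kappa$;
\item[(b)] a holomorphic vector bundle admitting a Hermitian metric whose curvature satisfies $|\Theta(z)|\le C\br z^\kappa$;
\item[(c)] a closed analytic subvariety $Z$ of pure dimension with $\vol(Z\cap X_R)\le CR^\kappa$ for $R\ge 1$.
\end{itemize}
The algebra of functions of finite order is denoted by $\cO_{\rm fo}(X)$.
\end{definition}

Passing to another algebraic embedding of $X$ only changes the constants and the exponents. The following theorem is proved in \S\ref{S5}.

\begin{theorem}
\label{main}
For every affine algebraic variety $X\subset\C^N$ of dimension $n$ there is a number $\rho=\rho(X)$ such that the following hold for all $r,s\ge n$.

{\em (A) The Oka principle with growth:} Every continuous map $f_0\colon X\to\Gr(r,r+s)$ is homotopic to a holomorphic map $f$ of exponent $\rho$.

{\em (B) The Oka principle with growth and approximation:} If $f_0$ is holomorphic near a compact $\cO(X)$-convex set $K$, then the map $f$ in {\rm (A)} can be chosen arbitrarily close to $f_0$, uniformly on $K$.
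\end{theorem}

Pulling back the tautological bundle and the Schubert varieties gives the next two results (see \S\ref{S6}).

\begin{corollary}
\label{bundles}
Let $X$ be smooth. Every topological complex vector bundle of rank $r\ge n$ on $X$ is isomorphic to a holomorphic vector bundle of finite order which is the range of an idempotent matrix over $\cO_{\rm fo}(X)$. In particular, the natural homomorphism
\[
  K_0(\cO_{\rm fo}(X))\longrightarrow K^0(X)
\]
to topological $K$-theory is surjective.
\end{corollary}

\begin{corollary}
\label{cycles}
Let $X$ be smooth and $1\le k\le n$. For every topological complex vector bundle $E$ on $X$, the Chern class $c_k(E)\in H^{2k}(X,\Z)$ is the fundamental class of a (possibly empty) analytic subvariety $Z\subset X$ of pure codimension $k$ and of finite order. If $n\le 2k+1$ then $Z$ can be chosen nonsingular.

Every class in $H^{2k}(X,\Q)$ is a positive rational multiple of the class of such a subvariety.
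\end{corollary}

We now describe the earlier work and the origin of our methods.

By Grauert's theorem \cite{Grauert}, every topological complex vector bundle on a Stein space has a holomorphic structure. Hence the even rational cohomology of a smooth affine variety is spanned by analytic cycles. Algebraic cycles do not suffice, since their classes are restricted by Hodge theory. Likewise, the Oka principle fails for regular maps to Grassmannians (L\'arusson and Truong \cite{LT}). A recent survey of these comparisons is \cite{ABH}.

Griffiths \cite[\S1]{Griffiths} proposed the functions of finite order as the smallest class that might realize the whole ring $K^0(X)$. He and Cornalba obtained the Oka principle with growth conditions for line bundles and divisors, and they left the problem open for higher rank and codimension \cite{Griffiths,CG}. Bundles of finite order were studied further by Maican \cite{Maican}. For a related result on affine curves see Forstneri\v c and Ohsawa \cite{FO}. To our knowledge, Corollary \ref{cycles} is new already for $H^4$ of affine fourfolds, the first case that does not reduce to line bundles. Two parts of the Oka principle with growth conditions are {\em not} settled here: existence in the ranks $1<r<n$, and uniqueness of the structure of finite order.

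We use a special case of Forstneri\v c's Oka principle for stratified fiber bundles over singular Stein spaces \cite{F}, which builds on the work of Gromov \cite{Gromov}. Our induction in \S\ref{S5} resembles its proof in \cite[\S5]{F}. That proof is an induction over an exhaustion of $X$. At each step the current section is thickened to a dominating spray, and the analysis is moved to an ambient Euclidean space. The outcome is a section that is good on a larger set and close to the old one on the smaller set. In \cite{F} this step is made one stratum at a time, by Runge approximation and gluing, and it gives no bounds.

To obtain bounds, we lift the problem to a space of Fredholm operators. There the spray consists of translations, and the strata to be avoided have codimension greater than $n$. (Compare the connectivity hypothesis in \cite[Theorem 7.1]{F}.) One step of the induction then takes us from $X_R$ to $X_{R^{2n+2}}$ at a cost that is polynomial in $R$.

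The lift exists because every class in $K^0(X)$ is the index of a {\em polynomial} family of Fredholm operators that is invertible modulo a Schatten ideal. We prove this in \S\ref{S2} and \S\ref{S3}. Proposition \ref{idempotent} is an explicit form of the fact that semi-topological $K$-theory maps onto topological $K$-theory once the Bott element is inverted (see Friedlander and Walker \cite{FW}). Its formula is modelled on weighted division kernels \cite{Berndtsson}. We remove the Bott element by Atiyah's index map \cite{Atiyah2}, keeping track of summability as in Connes \cite{Connes}. The principle that Schatten coefficients make algebraic $K$-theory topological appears in \cite{CuT,CoT}. In \S\ref{S4} we prove an approximation theorem which starts the induction.

\section{Polynomial families of idempotents}
\label{S2}
We need the following facts from semialgebraic geometry \cite[\S\S2.6, 9.2, 9.3]{BCR}. A continuous semialgebraic function on a closed semialgebraic subset of a Euclidean space has polynomial growth, and it has a continuous semialgebraic extension to the whole space. If the subset is compact, the function is H\"older continuous by the \L ojasiewicz inequality. Finally, there is a number $R_0\ge1$ such that $X_{R_0}$ is a finite polyhedron and a semialgebraic deformation retract of $X$ and of every $X_R$ with $R\ge R_0$. We fix $R_0$ and identify the $K$-groups of all these spaces. They are finitely generated.

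Identify $\bS=\C^N\cup\{\infty\}$ with the round sphere of dimension $2N$ by stereographic projection. Let $\cA$ be the algebra of continuous semialgebraic functions $\bS\to\C$.

\begin{proposition}
\label{idempotent}
For every topological complex vector bundle $E$ on $X$ there is a polynomial $e(z,w)=\sum_\alpha e_\alpha(w)z^\alpha$ in $z\in\C^N$, whose coefficients are square matrices over $\cA$, with the following properties:
\begin{itemize}
\item[(i)] $e^2=e$ on $X\times\bS$;
\item[(ii)] over $X_{R_0}\times\bS$, the matrix $e$ is homotopic through continuous idempotents to
\begin{equation}
\label{model}
  a(z)\otimes p_1(w)+(1-a(z))\otimes p_0.
\end{equation}
Here $a$ is a continuous projection with range isomorphic to $E$, $p_0$ is a constant idempotent, and $p_1$ is a continuous idempotent on $\bS$ such that $[p_1]-[p_0]$ generates $\widetilde K^0(\bS)\cong\Z$.
\end{itemize}
\end{proposition}

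\begin{proof}
{\em Step 1: A semialgebraic model of $E$.}
Over $X_{R_0}$ the bundle $E$ is the range of a continuous Hermitian projection. Approximate this projection by a Hermitian matrix of polynomials in $z,\bar z$, take the spectral projection for the eigenvalues greater than $1/2$, and compose with the retraction $X\to X_{R_0}$. This gives a continuous semialgebraic Hermitian projection $a$ on $X$ whose range is isomorphic to $E$.

Extend $a$ to a continuous semialgebraic Hermitian matrix $b$ on $\C^N$. On the open set $\Omega=\{\|b^2-b\|<1/4\}$ the number $1/2$ is not an eigenvalue of $b$. Hence the spectral projection of $b$ extends $a$ to a continuous semialgebraic projection on $\Omega$, still denoted by $a$. The function
\[
  \chi=\max\bigl\{0,\min\{1,\,2-16\|b^2-b\|\}\bigr\}
\]
is continuous and semialgebraic, it equals $1$ near $X$, and its support lies in $\Omega$.

{\em Step 2: The Koszul idempotent.}
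Let $\Lambda=\Lambda^{\rm ev}\oplus\Lambda^{\rm odd}$ be the exterior algebra of $\C^N$. For $v,q\in\C^N$ put $q\cdot v=\sum q_iv_i$, and let $\iota_v$ be contraction with $v$ with respect to this bilinear form. The square of $\iota_v+q\wedge$ is the scalar $q\cdot v$. Denote the two components of $\iota_v+q\wedge$ by $c_0\colon\Lambda^{\rm ev}\to\Lambda^{\rm odd}$ and $c_1\colon\Lambda^{\rm odd}\to\Lambda^{\rm ev}$. Set $u=1-q\cdot v$ and
\[
  p(v,q)=\begin{pmatrix}u\\ c_0\end{pmatrix}
  \begin{pmatrix}u&(1+u)c_1\end{pmatrix},
  \qquad p_0=\begin{pmatrix}0&0\\0&1\end{pmatrix}.
\]
Since $u^2+(1+u)c_1c_0=u^2+(1+u)(1-u)=1$, the endomorphism $p(v,q)$ of $\Lambda$ is idempotent, and $x\mapsto(ux,c_0x)$ maps $\Lambda^{\rm ev}$ isomorphically onto its range. Furthermore,
\begin{equation}
\label{difference}
  p(v,q)-p_0=u\begin{pmatrix}u&(1+u)c_1\\ c_0&-u\end{pmatrix}.
\end{equation}

{\em Step 3: Construction of $e$.}
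Let $h=(h_1,\ldots,h_m)$ be polynomials whose common zero set is $X$. Choose polynomial maps $Q_j\colon\C^{2N}\to\C^N$ with
\[
  h_j(w)-h_j(z)=Q_j(z,w)\cdot(w-z).
\]
Put $t=(1+\bar w\cdot z)/\br w^2$, so that $1-t=\bar w\cdot(w-z)/\br w^2$. For an integer $k\ge1$ define
\[
  q(z,w)=(1-\chi(w))\sum_j\frac{\overline{h_j(w)}}{|h(w)|^2}\,Q_j(z,w)
  +\chi(w)(1+t+\cdots+t^{k-1})\frac{\bar w}{\br w^2}.
\]
The first term is read as zero where $\chi=1$. For $z\in X$ we have $h(z)=0$, and therefore
\begin{equation}
\label{u}
  1-q(z,w)\cdot(w-z)=\chi(w)t^k.
\end{equation}

Let $\Delta(z,w)$ be the right hand side of (\ref{difference}) with $v=w-z$, $q=q(z,w)$ and $u=\chi t^k$. It is a polynomial in $z$ whose coefficients are continuous semialgebraic functions of $w\in\C^N$. The coefficients of $t$ are $O(\br w^{-1})$. Hence those of $u$ are $O(\br w^{-k})$, while those of $c_0$ and $c_1$ are $O(\br w^l)$ for an integer $l\ge1$ independent of $k$. Take $k=l+1$. Then the coefficients of $\Delta$ tend to zero at infinity, and they vanish where $\chi=0$. It follows that
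\begin{equation}
\label{e}
  e(z,w)=1\otimes p_0+a(w)\otimes\Delta(z,w)
\end{equation}
has coefficients over $\cA$, the second term being zero for $w\in\bS\setminus\Omega$. By (\ref{u}), on $X\times\Omega$ we have
\[
  e=a(w)\otimes p(w-z,q(z,w))+(1-a(w))\otimes p_0.
\]
This proves (i).

{\em Step 4: The homotopy.}
Choose $\eta>0$ such that $\chi=1$ on the closed $\eta$-neighborhood of $X_{R_0}$ in $\C^N$. Set
\[
  q'(v)=\frac{\bar v}{\max\{|v|^2,\eta^2\}},\qquad p_1(v)=p(v,q'(v)).
\]
Then $p_1(v)=p_0$ for $|v|\ge\eta$. By Step 2, the range of $p_1$ is the bundle on $\bS$ obtained by gluing $\Lambda^{\rm ev}$ over $\{|v|\le\eta\}$ to $\Lambda^{\rm odd}$ over $\{|v|\ge\eta\}$ by the map $\iota_v+\eta^{-2}\bar v\wedge$. This map is homotopic through isomorphisms to the Clifford multiplication $\iota_v+\bar v\wedge$. Thus $[p_1]-[p_0]$ is a Bott generator \cite{ABS}.

Let $z\in X_{R_0}$. We deform $e$ in three stages. First replace $q$ by
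\[
  q_\tau=(1-\tau)q(z,w)+\tau q'(w-z),\qquad 0\le\tau\le1,
\]
and $u$ by $u_\tau=1-q_\tau\cdot(w-z)$. The function $u_\tau$ vanishes where $\chi(w)=0$. As $w\to\infty$ we have $u_\tau=O(\br w^{-k})$ and $q_\tau=O(\br w^l)$, uniformly in $z$ and $\tau$. So (\ref{e}) gives a homotopy of continuous idempotents on $X_{R_0}\times\bS$, ending with
\[
  1\otimes p_0+a(w)\otimes\bigl(p_1(w-z)-p_0\bigr).
\]
The second term is now supported in $\{|w-z|\le\eta\}$. On this set we deform $a(w)$ to $a(z)$ through $a(w+\tau(z-w))$. Finally we deform $p_1(w-z)$ to $p_1(w)$ through $p_1(w-(1-\tau)z)$. The result is (\ref{model}).
\end{proof}

\section{Polynomial families of Fredholm operators}
\label{S3}
For $0<\delta\le1$ let $\cJ_\delta$ be the class of compact operators between Hilbert spaces whose singular values satisfy $\sigma_j=O(j^{-\delta})$. It is closed under addition and under composition with bounded operators.

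\begin{definition}
\label{tame}
Let $H$ and $H'$ be Hilbert spaces. A polynomial $T(z)\colon H\to H'$ in $z\in\C^N$ with bounded coefficients is a {\em tame family of type $(d,\delta)$} if there are polynomials $S(z)$, $A(z)$, $A'(z)$ with bounded operator coefficients such that
\begin{itemize}
\item[(i)] $T,S,A,A'$ have degree at most $d$,
\item[(ii)] the coefficients of $A$ and $A'$ belong to $\cJ_\delta$, and
\item[(iii)] $S(z)T(z)=1-A(z)$ and $T(z)S(z)=1-A'(z)$ for all $z\in X$.
\end{itemize}
\end{definition}

Recall the index of a norm continuous family of Fredholm operators $T(z)\colon H\to H'$ over a compact space \cite[Appendix]{Atiyah1}. There is a finite dimensional subspace $V\subset H'$ such that the maps $H\oplus V\to H'$, $(x,v)\mapsto T(z)x+v$, are all surjective. Their kernels form a vector bundle $F$, and $\ind T=[F]-\dim V$. This class is homotopy invariant and additive under direct sums, and a parametrix has the opposite index. In particular, a tame family has an index in $K^0(X_{R_0})=K^0(X)$.

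\begin{proposition}
\label{index}
There are $d\ge1$ and $0<\delta\le1$, depending only on $X$, such that every class in $K^0(X)$ is the index of a tame family of type $(d,\delta)$.
\end{proposition}

\begin{proof}
Let $D$ be an elliptic pseudodifferential operator of order zero between the half-spinor bundles of $\bS$ whose principal symbol agrees with that of the Dirac operator on unit covectors. Let $D'$ be a parametrix of $D$. The operators $1-D'D$ and $1-DD'$ are smoothing, so they belong to every $\cJ_\delta$. Orthonormal frames of the half-spinor bundles over $\bS\setminus\{\infty\}$ identify both spaces of $L^2$ sections with one Hilbert space $H_0$, compatibly with multiplication by functions.

We claim that for each $g\in\cA$ the commutators $[D,g]$ and $[D',g]$ lie in $\cJ_\delta$ for some $\delta>0$. For smooth $g$, the operator $[D,g]$ has order $-1$. By the closed graph theorem, its norm as a map from $L^2$ to the Sobolev space $W^{1,2}$ is at most $C\|g\|_{\mathcal C^k}$ for some fixed $k\ge1$. The inclusion $W^{1,2}\hookrightarrow L^2$ has singular values $O(j^{-1/(2N)})$. A function $g\in\cA$ is H\"older of some exponent $\gamma>0$, so for $0<t\le1$ there are smooth functions $g_t$ with $\|g-g_t\|_\infty\le Ct^\gamma$ and $\|g_t\|_{\mathcal C^k}\le Ct^{-k}$. Hence
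\[
  \sigma_j([D,g])\le C\bigl(t^\gamma+t^{-k}j^{-1/(2N)}\bigr).
\]
Taking $t=j^{-1/(4Nk)}$ proves the claim for $D$, and the proof for $D'$ is the same. By uniform approximation, both commutators are compact for every continuous $g$.

For a continuous idempotent $m\times m$ matrix $e$ on $\bS$, consider the operators
\[
  T_e=eDe+1-e,\qquad S_e=eD'e+1-e
\]
on $\C^m\otimes H_0$. We have
\begin{equation}
\label{parametrix}
  1-S_eT_e=e(1-D'D)e+eD'[D,e]e,
\end{equation}
and the same formula with $D$ and $D'$ interchanged holds for $1-T_eS_e$. Thus $T_e$ is Fredholm. It depends continuously on $e$ in the uniform norm, and its index is that of the Dirac operator twisted by the range of $e$.

Now let $e=e(z,\cdotp)$ be given by Proposition \ref{idempotent} for a bundle $E$. By (\ref{parametrix}) and the claim, $T(z)=T_{e(z,\cdotp)}$ is a tame family. Over $X_{R_0}$ it is homotopic, through Fredholm families, to
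\[
  a(z)\otimes T_{p_1}+(1-a(z))\otimes T_{p_0}.
\]
Hence $\ind T$ differs from $(\ind T_{p_1}-\ind T_{p_0})[E]$ by an integer. By the index theorem \cite{AS},
\[
  \ind T_{p_1}-\ind T_{p_0}=\pm\int_\bS{\rm ch}([p_1]-[p_0])=\pm1.
\]
The parametrix of $T$ is a tame family of the same type and of the opposite index. So both $[E]$ and $-[E]$ are realized up to integers.

Apply this to finitely many bundles that generate $K^0(X)$, and let $(d,\delta)$ be a common type of the resulting families. Every class is the index of a finite direct sum of these families and of a zero operator between finite dimensional spaces. Such a sum has type $(d,\delta)$.
\end{proof}

\section{An approximation theorem}
\label{S4}
We now describe maps to $Y=\Gr(r,r+s)$ by operators. Let $T\colon H\to H'$ be a Fredholm operator of index $r$, and let $\lambda\colon H\to\C^{r+s}$ be bounded. We regard the pair $(T,\lambda)$ as an operator $H\to H'\oplus\C^{r+s}$. Its {\em margin} is the largest number $\mu\ge0$ such that
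\[
  \|T^*y\|\ge\mu\|y\|\quad(y\in H'),\qquad
  \|(Tx,\lambda x)\|\ge\mu\|x\|\quad(x\in H).
\]
Adding an operator $L$ to $(T,\lambda)$ changes the margin by at most $\|L\|$. If $\mu>0$, then $T$ has a right inverse of norm at most $1/\mu$, and $\lambda$ is injective on the $r$-dimensional space $\ker T$. The point $\lambda(\ker T)\in Y$ depends holomorphically on the pair $(T,\lambda)$ as long as the margin is positive.

\begin{lemma}
\label{lipschitz}
If $(T_1,\lambda)$ and $(T_2,\lambda)$ have margins at least $\mu>0$, then
\[
  \dist\bigl(\lambda(\ker T_1),\lambda(\ker T_2)\bigr)\le C\|\lambda\|\,\mu^{-2}\|T_1-T_2\|,
\]
where $C$ depends only on $Y$.
\end{lemma}

\begin{proof}
A unit vector $v\in\lambda(\ker T_1)$ equals $\lambda x$ for some $x\in\ker T_1$ with $\|x\|\le1/\mu$. Applying the right inverse of $T_2$ to $T_2x=(T_2-T_1)x$ we find $x'\in\ker T_2$ with $\|x-x'\|\le\mu^{-2}\|T_1-T_2\|$. So the distance from $v$ to $\lambda(\ker T_2)$ is at most $\|\lambda\|\mu^{-2}\|T_1-T_2\|$. The supremum of these distances over $v$ is the gap between the two planes, which is comparable to their distance in $Y$.
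\end{proof}

We use the following case of \cite[Theorem 1.4]{F}. For the bundles that we need it goes back to Grauert \cite{Grauert}.

\begin{theorem}
\label{Oka}
Consider a holomorphic fiber bundle with a complex homogeneous fiber over a reduced Stein space $\Omega$, and a compact $\cO(\Omega)$-convex set $K$. Every continuous section that is holomorphic near $K$ is homotopic to holomorphic sections which approximate it uniformly on $K$.
\end{theorem}

In the next result the type of the family does not depend on the map or on the accuracy of the approximation.

\begin{proposition}
\label{approximation}
Let $(d,\delta)$ be as in Proposition \ref{index}. Given a holomorphic map $f_0\colon X\to Y$ and numbers $R'\ge R_0$ and $\epsilon>0$, there are a tame family $T(z)\colon H\to H'$ of type $(d+1,\delta)$, of index $r$ at every point of $X$, and a bounded operator $\lambda\colon H\to\C^{r+s}$ such that for all $z\in X_{R'}$ the pair $(T(z),\lambda)$ has positive margin and
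\[
  \dist\bigl(\lambda(\ker T(z)),f_0(z)\bigr)<\epsilon.
\]
\end{proposition}

\begin{proof}
Let $E=f_0^*\cU$, and choose a tame family $T_0$ of type $(d,\delta)$ and index $[E]$. We shall modify it several times, always denoting the current family by $T(z)\colon H\to H'$.

Fix $R''>R'$. Add a finite dimensional summand to $H$, as in the definition of the index, so that $T(z)$ is surjective for $z\in X_{R''}$. The kernels form a holomorphic vector bundle $F$ near $X_{R''}$, and $[F]-[E]$ is an integer. After adding a further finite dimensional summand on which $T$ vanishes, $F$ is topologically isomorphic to $E\oplus\C^m$ over $X_{R''}$ for some $m\ge0$.

Apply Theorem \ref{Oka} to the bundle of fiberwise isomorphisms from $F$ to $E\oplus\C^m$ over the Stein space $\Omega=X\cap\{|z|<R''\}$. We obtain holomorphic bundle maps
\[
  \phi\colon F\to\Omega\times\C^m,\qquad \psi\colon F\to\Omega\times\C^{r+s}
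\]
such that $\phi_z$ is surjective and $\psi_z$ maps $\ker\phi_z$ isomorphically onto $f_0(z)$. The components of $\phi$ and $\psi$ are holomorphic sections of $F^*$.

By compactness, the restrictions of finitely many bounded functionals $\ell_1,\ldots,\ell_k$ on $H$ span $F^*$ over $X_{R''}$. By Cartan's Theorem B, each holomorphic section of $F^*$ over $\Omega$ has the form $\sum g_j\ell_j$, where the $g_j$ are holomorphic in the ball $\{|z|<R''\}$. Replace the $g_j$ by Taylor polynomials. This gives maps $\widetilde\phi$ and $\widetilde\psi$ such that, for $z\in X_{R'}$, the map $\widetilde\phi_z$ is surjective and $\widetilde\psi_z$ maps $\ker\widetilde\phi_z$ isomorphically onto a plane at distance less than $\epsilon$ from $f_0(z)$.

Next we make the coefficients of these maps constant. Given a bounded functional $\ell$ on $H$ and an index $i$, replace $T(z)$ by
\[
  H\oplus\C\to H'\oplus\C,\qquad (x,y)\mapsto\bigl(T(z)x,\ y-z_i\ell(x)\bigr).
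\]
This preserves surjectivity, and the projection $(x,y)\mapsto x$ identifies the new kernel with the old one. On the kernel, the constant functional $y$ equals $z_i\ell$. After finitely many such moves, $\widetilde\phi$ and $\widetilde\psi$ are the restrictions to $F$ of constant operators $\phi'\colon H\to\C^m$ and $\lambda\colon H\to\C^{r+s}$.

Finally replace $T(z)$ by $(T(z),\phi')\colon H\to H'\oplus\C^m$. The pair $(T(z),\lambda)$ now has the stated properties over $X_{R'}$. The index of $T(z)$ equals $r$ on $X_{R'}$, and hence on $X$.

The final family is the sum of $T_0\oplus0$, where $0$ acts between finite dimensional spaces, and of a polynomial of degree at most one with coefficients of finite rank. If $S_0$ is the parametrix of $T_0$, then the parametrix $S_0\oplus0$ shows that $T$ is tame of type $(d+1,\delta)$.
\end{proof}

\section{Proof of Theorem \ref{main}}
\label{S5}
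From now on $r,s\ge n$. Let $T(z)\colon H\to H'$ be a tame family of index $r$ at every point of $X$, and let $\lambda\colon H\to\C^{r+s}$ be bounded. We thicken this pair to the spray
\[
  (z,L)\longmapsto(T(z),\lambda)+L,
\]
whose parameter is a compact operator $L\colon H\to H'\oplus\C^{r+s}$. Denote the margin of $(T(z),\lambda)+L$ by $\mu_L(z)$. The following proposition provides the inductive step.

\begin{proposition}
\label{step}
There are a number $c>0$, depending only on $n$ and on the type of $T$, a number $R_*\ge1$, and an increasing family $(\cL_R)_{R\ge R_*}$ of vector spaces of finite rank operators $H\to H'\oplus\C^{r+s}$ with the following property. If $R\ge R_*$, $0<\epsilon\le1$, and $L\in\cL_R$ satisfies $\|L\|\le1$, then there is $L'\in\cL_R$ such that
\[
  \|L'-L\|\le\epsilon\qquad\text{and}\qquad
  \mu_{L'}\ge\epsilon^{n+1}R^{-c}\ \ \text{on }X_R.
\]
\end{proposition}

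\begin{proof}[Proof of Theorem \ref{main}]
We grant Proposition \ref{step} for now. Part (A) is the case $K=\emptyset$ of part (B). By Theorem \ref{Oka} we may assume that $f_0$ is holomorphic on $X$. Choose $R'\ge R_0$ with $K\subset X_{R'}$. A map $X\to Y$ that is sufficiently close to $f_0$ on $X_{R'}$ is homotopic to $f_0$ over $X_{R_0}$, and hence over $X$. It therefore suffices to approximate $f_0$ on $X_{R'}$ by holomorphic maps $X\to Y$ of a fixed exponent.

Let $(T,\lambda)$ be given by Proposition \ref{approximation}. The type $(d+1,\delta)$ of $T$, and hence the number $c$, depend only on $X$. Choose $0<\epsilon\le1$ so small that for $\|L\|\le\epsilon$ the pair $(T(z),\lambda)+L$ has positive margin on $X_{R'}$ and still defines a map as close to $f_0$ there as required.

Set $\beta=2c+2$. Choose $R_1\ge\max\{R_*,4^{n+1}\}$ so large that
\[
  R_1^{-\beta}\le\epsilon,\qquad R_1^{-\beta}\le(\epsilon/2)^{n+1}R_1^{-c},
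\]
and put $R_{k+1}=R_k^{2n+2}$ for $k\ge1$. We construct operators $L_k\in\cL_{R_k}$ such that
\begin{itemize}
\item[(i)] $\|L_1\|\le\epsilon/2$ and $\|L_{k+1}-L_k\|\le\frac14R_k^{-\beta}$,
\item[(ii)] $\mu_{L_k}\ge R_k^{-\beta}$ on $X_{R_k}$.
\end{itemize}
Note that
\begin{equation}
\label{tail}
  \sum_{j\ge k}\tfrac14R_j^{-\beta}\le\tfrac12R_k^{-\beta},
\end{equation}
so (i) gives $\|L_k\|\le\epsilon\le1$ at every stage.

Proposition \ref{step}, applied with $R=R_1$, $L=0$ and the tolerance $\epsilon/2$, gives $L_1$. Given $L_k$, apply it with $R=R_{k+1}$, $L=L_k$ and the tolerance $\frac14R_k^{-\beta}$. The resulting operator $L_{k+1}$ satisfies (i), and on $X_{R_{k+1}}$ we have
\[
  \mu_{L_{k+1}}\ge4^{-n-1}R_k^{-(n+1)\beta}R_{k+1}^{-c}
  =4^{-n-1}R_{k+1}^{1-\beta}\ge R_{k+1}^{-\beta}.
\]
This closes the induction.

The sequence $L_k$ converges in norm to a compact operator $L$ with $\|L\|\le\epsilon$. By (ii) and (\ref{tail}) we have $\mu_L\ge\frac12R_k^{-\beta}$ on $X_{R_k}$ for every $k$. If $R_k\le R<R_{k+1}$, it follows that
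\begin{equation}
\label{margin}
  \mu_L\ge\tfrac12R_{k+1}^{-\beta}\ge\tfrac12R^{-(2n+2)\beta}\quad\text{on }X_R.
\end{equation}
Write $(T(z),\lambda)+L=(\widetilde T(z),\widetilde\lambda)$. Then $f(z)=\widetilde\lambda(\ker\widetilde T(z))$ is a holomorphic map $X\to Y$ that approximates $f_0$ on $X_{R'}$. The polynomial $\widetilde T$ has Lipschitz constant $O(R^d)$ on the ball of radius $R$. By Lemma \ref{lipschitz} and (\ref{margin}), the map $f$ has exponent
\[
  \rho=(4n+4)\beta+d,
\]
and this number depends only on $X$.
\end{proof}

The proof of Proposition \ref{step} uses two elementary lemmas. The second is a standard argument from random matrix theory; compare \cite{SST}.

\begin{lemma}
\label{net}
There is a constant $C$ such that, for $0<\theta\le1\le R$, the set $X_R$ contains a $\theta$-dense subset with at most $C(R/\theta)^{2n}$ points.
\end{lemma}

\begin{proof}
It suffices to treat one irreducible component $X'$, of dimension $m\le n$. Take a maximal $\theta$-separated subset of $X'\cap X_R$. The open balls of radius $\theta/2$ about its points are disjoint. By Lelong's inequality, each meets $X'$ in a set of volume at least $c_m\theta^{2m}$, where $c_m>0$. Since $X'$ is algebraic, the volume of $X'\cap X_{2R}$ is $O(R^{2m})$. (See \cite{Chirka} for both estimates.)
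\end{proof}

A complex Gaussian with mean $\zeta_0$ and variance $\tau^2$ is a random variable with density $(\pi\tau^2)^{-1}e^{-|\zeta-\zeta_0|^2/\tau^2}$ on $\C$.

\begin{lemma}
\label{gauss}
Let $\Phi$ be a random matrix with $j$ columns and at least $j+n$ rows. Assume that its entries are independent complex Gaussians with arbitrary means and with variances at least $\tau^2$. Then for every $\eta>0$,
\[
  {\rm Prob}\Bigl(\min_{|x|=1}|\Phi x|\le\eta\Bigr)\le j\bigl(\sqrt j\,\eta/\tau\bigr)^{2n+2}.
\]
\end{lemma}

\begin{proof}
Suppose that $|x|=1$ and $|\Phi x|\le\eta$. Some coordinate satisfies $|x_i|\ge1/\sqrt j$, so the $i$-th column lies within $\sqrt j\,\eta$ of the span of the others. Fix $i$ and condition on the other columns. Their span has codimension at least $n+1$, so there is an $(n+1)$-dimensional subspace orthogonal to it. The projection of the $i$-th column to this subspace is Gaussian with covariance at least $\tau^2I$, and hence its density is at most $(\pi\tau^2)^{-n-1}$. It lies in the ball of radius $\sqrt j\,\eta$ with probability at most $(\sqrt j\,\eta/\tau)^{2n+2}$. Now sum over $i$.
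\end{proof}

\begin{proof}[Proof of Proposition \ref{step}]
In this proof $(d,\delta)$ denotes the type of $T$, and $S,A,A'$ are as in Definition \ref{tame}. Put
\[
  M=R^{1+(d+1)/\delta}.
\]
We take $R$ large. The required size of $R$, and all constants, will be independent of $L$ and $\epsilon$.

{\em Reduction to finite matrices.}
Truncate the singular value expansion of each coefficient of $A$ and $A'$ after $\lceil R^{(d+1)/\delta}\rceil$ terms. The remainders have norm $O(R^{-d-1})$, so for $|z|\le R$ their total contribution to $A(z)$ and $A'(z)$ is $O(1/R)$.

Let $V'\subset H'$ be the sum of the ranges of the truncated coefficients of $A'$. This space increases with $R$, and we let $\cL_R$ be the space of all bounded operators $H\to V'\oplus\C^{r+s}$. Let $V\subset H$ be the sum of the ranges of the truncated coefficients of $A$ and of the images of $V'$ under the coefficients of $S$. Denote by $P$ and $P'$ the orthogonal projections onto $V$ and $V'$, and put $\nu=\dim V'$. For large $R$ and $|z|\le R$ we have
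\begin{equation}
\label{truncation}
  \|(1-P)A(z)\|\le\tfrac12,\qquad \|(1-P')A'(z)\|\le\tfrac12,\qquad S(z)V'\subset V.
\end{equation}
Moreover, $M$ bounds the Lipschitz constant of $T$ on $\{|z|\le R\}$, as well as each of the numbers
\[
  R,\qquad \dim V,\qquad \nu+r+s,\qquad 2\|S(z)\|,\qquad \|T(z)\|+\|\lambda\|+2.
\]

Fix $z\in X_R$ and let $T_1=(1-P')T(z)\colon H\to V'^\perp$. On $V'^\perp$ we have $T_1S(z)=1-(1-P')A'(z)$. By (\ref{truncation}), $T_1$ has a right inverse of norm at most $2\|S(z)\|\le M$. Since $T_1$ has index $r+\nu$, its kernel
\[
  W=T(z)^{-1}(V')
\]
has dimension $\nu+r$. The map $T_1\colon W^\perp\to V'^\perp$ has an inverse of norm at most $M$. For $x\in W$ we have $x=S(z)T(z)x+A(z)x$, and the first term lies in $V$. Hence $\|(1-P)x\|\le\|x\|/2$, which gives
\begin{equation}
\label{domination}
  \|Px\|\ge\|x\|/2,\qquad x\in W.
\end{equation}
This is the domination property of the spray: operators that factor through the fixed space $V$ control all perturbations on the varying spaces $W$.

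Let $L'\in\cL_R$. With respect to the decompositions $W^\perp\oplus W$ of the source and $V'^\perp\oplus(V'\oplus\C^{r+s})$ of the target,
\[
  (T(z),\lambda)+L'=\begin{pmatrix}T_1&0\\ \Psi&\Phi\end{pmatrix}.
\]
Let $\Phi_1\colon W\to V'$ be the first component of $\Phi$. Suppose that $\|L'\|\le2$, so that $\|\Psi\|\le M$, and that $\Phi$ and $\Phi_1^*$ are bounded below by a number $\eta\in(0,1]$. We claim that
\begin{equation}
\label{pointwise}
  \mu_{L'}(z)\ge\frac{\eta}{3M^2}.
\end{equation}
Indeed, if the block matrix maps $x=(x_1,x_2)$ to $y$, then
\[
  \|x_1\|\le M\|y\|,\qquad \|x_2\|\le\eta^{-1}(1+M^2)\|y\|,
\]
so $\|x\|\le3M^2\eta^{-1}\|y\|$. Likewise, given $y\in H'$, we can solve first for $x_1$ and then for $x_2$, using a right inverse of $\Phi_1$ of norm at most $1/\eta$. This shows that the $H'$-component of the block matrix has a right inverse of norm at most $3M^2/\eta$, and (\ref{pointwise}) follows.

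{\em Choice of the parameter.}
Let $\Gamma\colon V\to V'\oplus\C^{r+s}$ be a random operator whose entries in orthonormal bases are independent complex Gaussians with mean $0$ and variance $1$. Set
\[
  L'=L+\frac{\epsilon}{2M}\,\Gamma P\in\cL_R,\qquad
  \eta=\epsilon^{n+1}M^{-6n-3},\qquad \theta=\frac{\eta}{6M^3}.
\]
The squared Hilbert--Schmidt norm of $\Gamma$ has expectation at most $M^2$. So with probability at least $3/4$ we have $\|\Gamma\|\le2M$, and then $\|L'-L\|\le\epsilon$ and $\|L'\|\le2$.

For a fixed $z\in X_R$, choose an orthonormal basis $(x_i)$ of $W$ that diagonalizes the Hermitian form $\|Px\|^2$. The vectors $Px_i$ are orthogonal, and they have length at least $1/2$ by (\ref{domination}). In this basis, and in orthonormal bases of $V'$ and $\C^{r+s}$, the entries of $\Phi$ are therefore independent complex Gaussians with variances at least $(\epsilon/(4M))^2$. The matrices $\Phi$ and $\Phi_1^*$ have sizes
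\[
  (\nu+r+s)\times(\nu+r)\qquad\text{and}\qquad(\nu+r)\times\nu.
\]
Since $r,s\ge n$, Lemma \ref{gauss} applies to both. The probability that one of them is not bounded below by $\eta$ is at most $2M(4M^2\eta/\epsilon)^{2n+2}$.

By Lemma \ref{net}, $X_R$ has a $\theta$-dense subset with at most $C(6M^4/\eta)^{2n}$ points. The probability of a failure at some point of this subset is at most
\[
  C'M^{12n+5}\,\eta^2\,\epsilon^{-2n-2}=C'/M,
\]
which is less than $1/2$ for large $R$. Hence there is a choice of $\Gamma$ for which $\|L'-L\|\le\epsilon$ and (\ref{pointwise}) holds at every point of the subset. The function $\mu_{L'}$ is $M$-Lipschitz on $X_R$, so on all of $X_R$ we get
\[
  \mu_{L'}\ge\frac{\eta}{3M^2}-M\theta=\frac{\eta}{6M^2}\ge\epsilon^{n+1}M^{-6n-6}.
\]
This proves the proposition with $c=(6n+6)(1+(d+1)/\delta)$.
\end{proof}

\section{Vector bundles and cycles of finite order}
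\label{S6}
In this section $X$ is smooth. It has the homotopy type of a finite complex of dimension at most $2n$. Hence every complex vector bundle of rank $r$ on $X$ is the pull-back of $\cU$ by a continuous map $X\to\Gr(r,r+n)$, and every class in $K^0(X)$ differs by an integer from the class of a bundle of rank $n$.

\begin{proof}[Proof of Corollary \ref{bundles}]
By Theorem \ref{main}, the given bundle is isomorphic to $E=f^*\cU$ for a holomorphic map $f\colon X\to\Gr(r,r+n)$ of exponent $\rho$. The curvature of the induced metric on $E$ is the pull-back of the curvature of $\cU$, so its norm is $O(|df|^2)=O(\br z^{2\rho})$. Thus $E$ has finite order, and the same bound holds for $f^*\cQ$.

Let $\Pi(z)\colon\C^{r+n}\to E_z$ be the orthogonal projection. It is the identity on $E$, so $\dibar\Pi$ is a closed $(0,1)$-form with values in $F={\rm Hom}(f^*\cQ,E)$. Its norm is $O(\br z^\rho)$. The norm of the Ricci curvature of $\omega$ is a continuous semialgebraic function on $X$, so it has polynomial growth. Hence, for large $C$ and $\kappa$, the weight $\varphi=C\br z^\kappa$ satisfies
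\[
  \mathrm i\,\Theta(F\otimes K_X^{-1})+\mathrm i\,\partial\dibar\varphi\otimes{\rm Id}\ge\omega\otimes{\rm Id}
\]
in the sense of Nakano. Under this condition, the $L^2$ existence theorem on Stein manifolds \cite[Chapter VIII, \S6]{Demailly} gives a section $v$ of $F$ with
\[
  \dibar v=\dibar\Pi,\qquad
  \int_X|v|^2e^{-\varphi}\,\omega^n\le\int_X|\dibar\Pi|^2e^{-\varphi}\,\omega^n<\infty.
\]
As a matrix, $v$ takes values in $E$ and vanishes on $E$. So $\Pi-v$ is a holomorphic idempotent matrix with range $E$. Each of its entries $g$ is square integrable with the weight $e^{-\varphi}$. The mean value inequality on complex submanifolds of $\C^N$,
\[
  |g(z)|^2\le C_n\int_{X\cap\{|\zeta-z|<1\}}|g|^2\,\omega^n,
\]
shows that $g\in\cO_{\rm fo}(X)$. The surjectivity statement follows from the remarks preceding this proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cycles}]
Choose a bundle of rank $n$ that is stably inverse to $E$, and apply Theorem \ref{main} to its classifying map. We obtain a holomorphic map $f\colon X\to Y=\Gr(n,2n)$ of exponent $\rho$ with $f^*c_k(\cQ)=c_k(E)$. The Schubert variety
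\[
  \Sigma=\{W\in Y\colon W\cap\C^{n-k+1}\ne0\}
\]
has codimension $k$ and class $c_k(\cQ)$. It is stratified by the dimension of $W\cap\C^{n-k+1}$, and all strata except the open one have codimension at least $2k+2$ in $Y$.

The unitary group $G={\rm U}(2n)$ acts transitively on $Y$. By Sard's theorem, for almost every $g\in G$ the map $f$ is transverse to all strata of $g\Sigma$. For such $g$, the set $Z_g=f^{-1}(g\Sigma)$ is a subvariety of pure codimension $k$ with fundamental class $c_k(E)$. It is nonsingular if $n\le2k+1$.

The incidence space $\{(g,W)\in G\times Y\colon W\in g\Sigma\}$ is a fiber bundle over $Y$. Integrating the Haar volume form of $G$ along its fibers gives an invariant, and hence smooth, $2k$-form $\gamma$ on $Y$. Fiber integration commutes with pull-back by $f$, which yields the Crofton formula
\[
  \int_G\Bigl(\int_{Z_g\cap X_R}\omega^{n-k}\Bigr)dg=\int_{X_R}f^*\gamma\wedge\omega^{n-k}.
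\]
Since $|df|=O(R^\rho)$ on $X_R$ and $\vol X_R=O(R^{2n})$, the right hand side is $O(R^{2k\rho+2n})$. Put $\kappa=2k\rho+2n+1$. Then the function
\[
  g\longmapsto\sum_{j\ge0}2^{-j\kappa}\vol(Z_g\cap X_{2^j})
\]
is integrable on $G$, so it is finite almost everywhere. Thus $\vol(Z_g\cap X_R)=O(R^\kappa)$ for almost every $g$. This proves the first part.

Let $\alpha\in H^{2k}(X,\Q)$. The Chern character is a rational isomorphism, so there are $\xi\in K^0(X)$ and an integer $m>0$ with ${\rm ch}(\xi)=(-1)^{k-1}m\alpha$. Newton's identities give $c_k(\xi)=(k-1)!\,m\alpha$ in rational cohomology. It remains to apply the first part to a bundle whose class differs from $\xi$ by an integer.
\end{proof}

\begin{remark}
The proofs show that the exponents $\kappa$ in both corollaries can be chosen to depend only on $X\subset\C^N$. We make no claim that they are optimal.

The hypothesis $r,s\ge n$ was used only when applying Lemma \ref{gauss}. In smaller ranks the degenerate operators have codimension at most $n$, so general position no longer avoids them. Theorem \ref{Oka} still gives holomorphic maps in that range, but our argument does not control their growth.
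\end{remark}

\end{document}
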